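\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\ni{\noindent}
\def\bG{\mathbf{G}}
\def\bB{\mathbf{B}}
\def\bH{\mathbf{H}}
\def\bP{\mathbf{P}}
\def\bT{\mathbf{T}}
\def\bR{\mathbf{R}}
\def\bC{\mathbf{C}}
\def\bZ{\mathbf{Z}}
\def\PP{\mathbb{P}}
\def\la{\langle}
\def\ra{\rangle}
\def\End{\mathrm{End}}
\begin{document}

\centerline{\bf Tits systems of every spherical type in anisotropic groups}
\vskip5mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\it Abstract.} We will show that the group of rational points of a nontrivial anisotropic semi-simple group, over any field, has Tits systems of every spherical type that occurs in any group at all. For example, $\mathrm{SO}_3(\bR)$ has a Tits system of type $E_8$. The same is true of $\mathrm{SL}_n(\bZ)$ and of most isotropic simple groups. As a consequence, we determine the Weyl groups of all Tits systems in compact connected nonabelian Lie groups.

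\vskip4mm
\centerline{\bf 1. Introduction}
\vskip2mm

\ni{\bf 1.1.} All Tits systems in this paper have finite rank. Let $(B,N)$ be a Tits system with Weyl group $(W,S)$, and put $H=B\cap N$. It is {\it spherical} if $W$ is finite, {\it saturated} if $H=\bigcap_{n\in N}nBn^{-1}$, and {\it weakly-split} if $B=HU$ for some nilpotent normal subgroup $U$ of $B$.

We call a Coxeter system {\it admissible} if it is finite and has no irreducible component of type $H_3$ or $H_4$. By a theorem of Tits [18], the Weyl group of every spherical Tits system is admissible.

\ni{\bf 1.2.} Let $\bG$ be a connected reductive group over a field $k$. The standard Tits system in $\bG(k)$ is trivial exactly when the derived group of $\bG$ is $k$-anisotropic. Caprace and Marquis [5] asked whether an anisotropic group can admit a Tits system. They proved that every Tits system in a compact group is spherical, and conjectured that split spherical Tits systems in anisotropic groups are trivial. After partial results in [5] and [3], Prasad [12] proved the conjecture, even for weakly-split systems. He also showed that in an isotropic group a weakly-split spherical Tits system is standard, under natural conditions.

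This leaves open what happens without a splitting. A thick irreducible spherical building of rank at least $3$ is automatically Moufang [17], so one might expect the splitting to be superfluous in large rank. We will prove that, on the contrary, without it the Weyl group is subject to no restriction.

\ni{\bf Theorem A.} {\em Let $k$ be any field and $\bG$ a connected reductive $k$-group whose derived group is nontrivial and $k$-anisotropic. For every admissible $(W,S)$ there is a saturated Tits system $(B,N)$ in $\bG(k)$ with Weyl group $(W,S)$, such that $B$ has infinite index in $B\cup BsB$ for all $s\in S$.}

\ni{\bf Corollary.} {\em Let $G$ be a compact connected nonabelian Lie group, or the group of rational points of a nontrivial anisotropic semi-simple group over a local field. A Coxeter system is the Weyl group of a Tits system in $G$ if and only if it is admissible.}

Theorem A is a consequence of the following result, which also covers arithmetic groups and most isotropic groups.

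\ni{\bf Theorem B.} {\em Let $\bG$ be an adjoint simple algebraic group over an algebraically closed field. Let $\Gamma$ be a Zariski-dense subgroup containing an element of infinite order. Assume one of the following:
\begin{enumerate}
\item[(a)] $\bG$ is of type $A$, $D$ or $E$;
\item[(b)] $\Gamma$ has no nontrivial unipotent element;
\item[(c)] $\bG$ is defined over a subfield $k$ with $\Gamma\subseteq\bG(k)$, and $\bG$ is either of type $B_n$ and $k$-rank at most $1$, or non-split of type $C_n$, $F_4$ or $G_2$.
\end{enumerate}
Then for every admissible $(W,S)$ with $S\ne\emptyset$, the group $\Gamma$ acts faithfully and strongly transitively on a building of type $(W,S)$ with infinite panels.

If $W$ is the Weyl group of an adjoint semi-simple group $\bH$ over a countable algebraically closed field $k_0$, of any characteristic, we may take the building of $\bH$ over a suitable extension $K$ of $k_0$. The action is then given by an embedding $\Gamma\to\bH(K)\rtimes\mathrm{Aut}(K/k_0)$ under which $\Gamma$ acts transitively on $\bH(K)$.}

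Thus, for every $n\geq2$, each of $\mathrm{SO}_3(\bR)$ and $\mathrm{PSL}_3(\bZ)$ is isomorphic to a group of collineations of an $n$-dimensional projective space over a field, transitive on the ordered projective frames. In particular, the splitting in the theorems of [12] cannot be replaced by the Moufang condition.

\ni{\it Remark 1.} Let $\bG$ be absolutely simple over a field $k$ which is not algebraic over a finite field. Theorem B provides Tits systems of all admissible types in $\bG(k)$, unless $\bG$ is split of type $C_n$ $(n\geq2)$, $F_4$ or $G_2$, or is of type $B_n$ and $k$-rank at least $2$. We do not know what happens for these exceptions. The obstacle to our method is the presence of identities with constants (cf.\,[19]). For instance, in a symplectic group in characteristic not $2$, a transvection commutes with its conjugate under any involution.

\ni{\it Remark 2.} The closest earlier result is due to Tits ([17], 11.14): the building of a semi-simple group is also the building of a Tits system in a free group of infinite rank. Non-split Tits systems of rank $2$ are obtained from free constructions in [18] and [14]. In these examples the group is made to fit the building, whereas here it is given in advance. Tits systems of rank $1$ amount to $2$-transitive actions, and these are known in many groups, including some anisotropic ones ([12], \S4; [9]; [7]). Our concern is with rank at least $2$, where we know of no earlier irreducible spherical example in an anisotropic group.

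\ni{\bf 1.3. The method.} We construct a building generated by a family $(x_a)_{a\in\Gamma}$ of ``frames'', that is, marked apartments, on which $\Gamma$ acts by $g\,x_a=x_{ga}$. Any further frame $q$ is determined by finitely many of the $x_a$. To bring it into the orbit we impose the equation $x_\gamma=q$ together with all its translates, for a well-chosen $\gamma$. In \S3 we find elements $\gamma$ which are sufficiently free. In \S4 we deduce that the equations fit together like the edges of a forest. In \S5 we show that they therefore have a generic solution, which is invariant because it is unique. Theorems B and A are proved in \S6 and \S7.

The ping-pong in \S3 descends from Tits [16] and Margulis and Soifer [10]. The plan of enlarging a small set step by step follows the constructions of highly transitive actions in [9] and [7]. Propositions 1 and 2 use ideas from [6] and [1], and Lemma 1 is an elementary form of Guivarc'h's regularity estimate [8].

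\vskip4mm
\centerline{\bf 2. Preliminaries}
\vskip2mm

\ni{\bf 2.1.} An action on a building is {\it strongly transitive} if it preserves types and is transitive on the pairs consisting of an apartment and a chamber in it. If the building is thick, the stabilizers $B$ of the chamber and $N$ of the apartment form a saturated Tits system of the type of the building. The index of $B$ in $B\cup BsB$ is the cardinality of a panel of type $s$ ([2], \S6.2).

\ni{\bf 2.2. Free elements.} Let $\Sigma$ be a subset of a group $\Gamma$ with $1\in\Sigma$. A {\it $\Sigma$-word} is a formal expression
$$w=s_0t^{\epsilon_1}s_1\cdots t^{\epsilon_r}s_r\qquad(r\geq1,\ s_i\in\Sigma,\ \epsilon_i=\pm1),$$
in which $s_i\neq1$ whenever $0<i<r$ and $\epsilon_{i+1}=-\epsilon_i$. We say that $\gamma\in\Gamma$ is {\it free from} $\Sigma$ if $w(\gamma)\neq1$ for all $\Sigma$-words $w$, and each element of $\Gamma$ equals $w(\gamma)$ for only finitely many $w$. We write $\Sigma[\gamma]$ for the union of $\Sigma$ and the set of all $w(\gamma)$.

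\ni{\bf 2.3. Transverse elements.} Let $\bG$ be as in Theorem B, with a Borel subgroup $\bB$ and a maximal torus $\bT\subset\bB$. Let $\lambda$ be the highest root or the highest short root, and $V_\lambda$ the irreducible module of highest weight $\lambda$. This module is self-dual. Let $v$ be a highest weight vector, and $\ell$ a nonzero linear form which vanishes on all weight spaces except the lowest.

We call $s\in\bG$ {\it $\lambda$-transverse} if $\ell(a^{-1}sav)\neq0$ for some $a\in\bG$. This does not depend on $\bB$ and $\bT$. The elements which are not $\lambda$-transverse form a closed set, stable under conjugation.

\vskip4mm
\centerline{\bf 3. Four basic propositions}
\vskip2mm

\ni{\bf Proposition 1.} {\em Under the hypotheses of Theorem B, $\lambda$ can be chosen so that every nontrivial element of $\Gamma$ is $\lambda$-transverse.}

\ni{\it Proof.} We let $\bG$ act on its own building, and first prove:

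$(*)$ {\it If $s$ stabilizes a panel of type $\alpha$ and acts nontrivially on it, where the simple root $\alpha$ has the same length as $\lambda$, then $s$ is $\lambda$-transverse.}

A conjugate of $s$ lies in $\bB r_\alpha\bB$, where $r_\alpha$ is the reflection in $\alpha$. Suppose that $\beta$ is a positive root and $\alpha'$ is a simple root with $\la\beta,\alpha'^\vee\ra<0$. Then the length of $r_{\alpha'}r_\beta r_{\alpha'}$ exceeds that of $r_\beta$ by $2$. So a representative of $r_{\alpha'}$ conjugates $\bB r_\beta\bB$ into $\bB r_{\beta'}\bB$, where $\beta'=r_{\alpha'}\beta$ is higher than $\beta$. Repeating this, we find a conjugate $s'\in\bB r_\lambda\bB$ of $s$. Then $\ell(s'v)\neq0$, which proves $(*)$.

A nontrivial element fixes some chamber but not all chambers. So it acts nontrivially on some panel which it stabilizes, and case (a) follows.

Assume now that there are two root lengths, take $\lambda$ short, and let $s\in\Gamma$ be nontrivial and not $\lambda$-transverse. Its semi-simple part lies in the closure of its conjugacy class, so is not $\lambda$-transverse either. Conjugate this part into $\bT$ and apply $(*)$ to the panels of the standard apartment. We see that it is killed by all short roots. These generate the root lattice, so $s$ is unipotent. This settles case (b), and we turn to (c).

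In type $B_n$ we have $\bG=\mathrm{SO}(q)$ for a quadratic form $q$ whose Witt index is the $k$-rank. If $f$ is the polar form of $q$, then $V_\lambda$ is the natural module modulo the radical of $f$, and $\ell=f(\,\cdot\,,v)$. So $f(sy,y)$ vanishes on the quadric $q=0$, and hence equals $cq(y)$ for a constant $c$. Then $q(sy-y)=(2-c)q(y)$, and $c=2$ because $s-1$ is nilpotent. Thus the image of $s-1$ is a nonzero totally singular $k$-subspace. Its dimension is the rank of the alternating form $f(sy-y,y')$, and so is at least $2$. This contradicts (c).

In types $C_n$, $F_4$ and $G_2$, in every characteristic, the closure of each nontrivial unipotent class other than that of the long root elements contains the short root elements (see the closure relations in [13]). Short root elements are $\lambda$-transverse by $(*)$. So $s$ is conjugate to the root element $u=x_\theta(1)$, where $\theta$ is the highest root.

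Let $\bP$ be the parabolic subgroup normalizing the root group of $\theta$, and let $m>0$ be the number of roots $\beta$ with $\la\beta,\theta^\vee\ra=-1$. The centralizer of $u$ is a subgroup of codimension $1$ in $\bP$, so the class of $u$ has dimension $m+2$. The image of $\mathrm{Ad}(u)-1$ contains the $m$ root vectors $e_{\beta+\theta}$. It contains $e_\theta$, since $d\theta\neq0$ in the adjoint group. It also contains $h_\theta$, which is nonzero since $d\beta(h_\theta)=-1$. Hence the scheme-theoretic centralizer of $u$ is smooth, and $s=aua^{-1}$ with $a$ rational over the separable closure of $k$.

The subgroup $a\bP a^{-1}$ depends only on $s$, so it is defined over $k$. By the tables in [15], a group of type $C_n$, $F_4$ or $G_2$ with a parabolic $k$-subgroup of this type is split. This again contradicts (c).\hfill$\square$

In the rest of this section we use only the following: $\Gamma$ is Zariski-dense in $\bG$, it has an element of infinite order, and its nontrivial elements are $\lambda$-transverse.

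\ni{\bf Proposition 2.} {\em Let $\Gamma$ be countable. We may take the ground field to be a complete algebraically closed valued field $L$, in such a way that there are an irreducible $\bG$-module $V$ of dimension $d\geq2$ and an element $g\in\Gamma$ with these properties.
\begin{enumerate}
\item[(i)] In $\PP(\End V)$, $g^{\pm n}$ tends to $v^\pm\otimes\ell^\pm$ as $n\to\infty$, where $v^\pm\in V$, $\ell^\pm\in V^*$ and $\ell^\pm(v^\pm)=1$.
\item[(ii)] For $1\neq s\in\Gamma$, neither $\ell^-(a^{-1}sav^+)$ nor $\ell^+(a^{-1}sav^-)$ vanishes for all $a\in\bG$.
\end{enumerate}}

\ni{\it Proof.} The group $\Gamma$ is rational over a countable algebraically closed field. Some element of $\Gamma$ has an eigenvalue on $V_\lambda$ which is not a root of unity. This is clear in positive characteristic. In characteristic zero, $\Gamma$ contains semi-simple elements of infinite order by Theorem 3 of [16]. Choose an absolute value for which this eigenvalue does not have modulus $1$, extend it to the whole field, and complete. So $L$ is either $\bC$ or non-archimedean.

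Let $m$ be the least number of eigenvalues of maximal modulus, counted with multiplicity, of an element of $\Gamma$ on $V_\lambda$. Then $m<\dim V_\lambda$. There is a constant $C$ such that
$$\|h\|^m\leq C\,\|\wedge^mh\|\qquad(h\in\Gamma).\eqno(1)$$
Indeed, $\Gamma$ contains a basis of $\End V_\lambda$ by Burnside's theorem. For some $c$ in this basis, $|\mathrm{tr}(hc)|$, and hence the spectral radius of $hc$, is at least a fixed multiple of $\|h\|$. The $m$-th power of this radius is the spectral radius of $\wedge^m(hc)$, which gives (1).

Let $g$ attain the minimum $m$, and let $\rho>1$ be its spectral radius. Let $V^\pm$ be the sum of its generalized eigenspaces for the eigenvalues of modulus $\rho^{\pm1}$, and $\pi^\pm$ the spectral projection onto $V^\pm$. Both spaces have dimension $m$, by self-duality. On $\wedge^mV_\lambda$, property (i) holds with $v^\pm$ spanning $\wedge^mV^\pm$.

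Choose $\bT$ containing the semi-simple part of $g$, and $\bB$ so that the positive roots have modulus at least $1$ on it. Then $v\in V^+$ and $\ell=\ell\pi^-$. So each $s\neq1$ has a conjugate $s'$ in $\Gamma$ with $\pi^-s'\pi^+\neq0$. The elements $h_n=g^{-n}s'g^n$ then satisfy $\|h_n\|\geq\rho^{2n}e^{-o(n)}$, and (1) gives $\|\wedge^mh_n\|\geq\rho^{2mn}e^{-o(n)}$. If $\ell^-(s'v^+)$ were zero, $\|\wedge^mh_n\|$ would grow at a smaller exponential rate. This proves the first half of (ii) on $\wedge^mV_\lambda$. The second half follows on replacing $g$ by $g^{-1}$.

Let $V_1$ be the submodule generated by $v^+$, and $V_2$ the largest submodule of $V_1$ on which $\ell^+$ vanishes. A submodule on which $\ell^\pm$ is nonzero contains $v^\pm$. So $V=V_1/V_2$ is irreducible. By (ii), $v^-\in V_1$ and $v^-\notin V_2$, and therefore $\ell^-$ vanishes on $V_2$. Hence (i) and (ii) pass to $V$.\hfill$\square$

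\ni{\bf 3.1.} We keep this notation. We give $V$ a Hermitian norm if $L=\bC$, and a maximum norm otherwise. On $\PP(V)$, and likewise on $\PP(V^*)$, we use the metric $\mathrm{dist}(x,y)=\|x\wedge y\|/(\|x\|\|y\|)$. A set is {\it $\delta$-null} if its $\delta$-dimensional Hausdorff measure is zero.

\ni{\bf Lemma 1.} {\em There is a $\delta>0$ with the following property. If $\Lambda\subset\PP(V)$ and $\Lambda^*\subset\PP(V^*)$ are compact and $\delta$-null, there is an $a\in\Gamma$ with $\varphi(av^+)\neq0$ for all $\varphi\in\Lambda^*$ and $\ell^-(a^{-1}x)\neq0$ for all $x\in\Lambda$. The same holds with $v^-,\ell^+$ in place of $v^+,\ell^-$.}

\ni{\it Proof.} By density and irreducibility, there are $a_1,\dots,a_{2d}\in\Gamma$ such that any $d$ of the vectors $a_iv^+$ are independent, any $d$ of the forms $\ell^-a_i^{-1}$ are independent, and all $\ell^+(a_iv^+)$ and $\ell^-(a_i^{-1}v^-)$ are nonzero. There is then a $c>0$ such that, for every $\psi\in V^*$, the inequality
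$$|\psi(a_iv^+)|\geq c\,\|\psi\|\,\|a_iv^+\|\eqno(2)$$
fails for fewer than $d$ indices $i$. Put $h_i=a_ig^n$, with $n$ large. For every product $w$ of the $h_j$ which begins with $h_i$, the line of $wv^+$ is close to that of $a_iv^+$. So we may assume that (2) implies $|\psi(wv^+)|\geq\frac c2\|\psi\|\|wv^+\|$ for all such $w$. Let $M\geq2$ bound the numbers $\|h_i\|\|h_i^{-1}\|$.

Fix $0\neq\varphi\in V^*$, and let $a=h_{i_1}\cdots h_{i_r}$ be a uniformly random product. Call step $j$ successful if (2) holds for $i=i_j$ and $\psi=\varphi h_{i_1}\cdots h_{i_{j-1}}$. Given the earlier steps, each step fails with probability less than $1/2$. If one of the first $j$ steps is successful, then
$$|\varphi(av^+)|\geq\tfrac c2M^{-j}\|\varphi\|\,\|av^+\|,$$
and so no form at distance less than $\frac c2M^{-j}$ from $\varphi$ vanishes on $av^+$.

Put $\delta=\log2/\log M$. We have shown that, for $r$ large, a given ball of radius $\varepsilon$ in $\PP(V^*)$ contains a form vanishing on $av^+$ with probability at most $C\varepsilon^\delta$. Here $C$ does not depend on the ball. After decreasing $c$ and increasing $n$, the same argument in $V^*$ applies to $\ell^-a^{-1}$ and balls in $\PP(V)$. Cover $\Lambda$ and $\Lambda^*$ by finitely many balls with $C\sum\varepsilon^\delta<1$. For large $r$, some $a$ is then as required. For the last assertion, replace $g$ by $g^{-1}$ and take the smaller of the two values of $\delta$.\hfill$\square$

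\ni{\bf 3.2.} For $h\in\mathrm{GL}(V)$ put $\sigma(h)=\|\wedge^2h\|/\|h\|^2$. Let $\xi(h)\in\PP(V)$ be the line of $hy$, where $y$ is a unit vector with $\|hy\|=\|h\|$. Define $\xi^*(h)\in\PP(V^*)$ in the same way from the transpose of $h$. In $\PP(\End V)$, the element $h$ is within $O(\sigma(h))$ of $\xi(h)\otimes\xi^*(h)$. The definitions give
$$\mathrm{dist}(\xi(pq),\xi(p))\leq\frac{\|\wedge^2p\|\,\|q\|}{\|p\|\,\|pq\|}.\eqno(3)$$

Fix $\delta$ as in Lemma 1. We call a subset $\Sigma$ of $\Gamma$ containing $1$ {\it thin} if it satisfies these two conditions:
\begin{enumerate}
\item[(t1)] $\sum_{s\in\Sigma}\sigma(s)^\delta<\infty$.
\item[(t2)] There are $\delta$-null sets $\Lambda\subset\PP(V)$ and $\Lambda^*\subset\PP(V^*)$ such that every sequence of distinct elements of $\Sigma$ has a subsequence converging in $\PP(\End V)$ to some $x\otimes\varphi$ with $x\in\Lambda$, $\varphi\in\Lambda^*$.
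\end{enumerate}
A thin set is relatively compact in $\PP(\End V)$, so $\Lambda$ and $\Lambda^*$ may be taken compact. The set $\{1\}$ is thin. If $\Sigma$ is thin and $E$ is a finite set containing $1$, then $E\Sigma E$ is thin, because $\Gamma$ acts by bi-Lipschitz maps.

\ni{\bf Proposition 3.} {\em Let $\Gamma$ be countable and $\Sigma$ thin. There is a $\gamma\in\Gamma$, free from $\Sigma$, such that $\Sigma[\gamma]$ is thin.}

\ni{\it Proof.} For $a,b\in\Gamma$, let $x^+,\varphi^-,x^-,\varphi^+$ be unit multiples of $av^+$, $\ell^-a^{-1}$, $bv^-$, $\ell^+b^{-1}$. We first choose $a$, $b$ and $0<c\leq1$ so that
$$|\varphi^\epsilon(sx^{\epsilon'})|\geq c\|s\|\quad\text{for all $s\in\Sigma$ and all signs, unless $s=1$ and $\epsilon\neq\epsilon'$.}\eqno(4)$$
Lemma 1 gives a pair $(a_0,b_0)$ for which $\varphi^\epsilon(sx^{\epsilon'})\neq0$ at every accumulation point $s$ of $\Sigma$. By compactness, there is a finite set $\Sigma_0\subseteq\Sigma$ such that (4) holds for $s\notin\Sigma_0$, with a fixed $c$, whenever the four lines attached to $(a,b)$ are close to those attached to $(a_0,b_0)$.

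The pairs $(a,b)$ with this property are Zariski-dense in $\bG\times\bG$. Indeed, for $a',b'\in\Gamma$ outside a proper closed set, they include $(a_0g^na',b_0g^{-n}b')$ for all large $n$, and the Zariski-closure of these pairs contains $(a_0a',b_0b')$. For $s\in\Sigma_0$, each of the required conditions $\varphi^\epsilon(sx^{\epsilon'})\neq0$ defines a nonempty open set of pairs. For $\epsilon\neq\epsilon'$ this is Proposition 2(ii), and for $\epsilon=\epsilon'$ we may take $b=sa$ or $a=sb$. So (4) can be achieved, after decreasing $c$.

Put $\gamma=ag^nb^{-1}$. In the estimates below we rescale each $s\in\Sigma$ to have norm $1$, and we rescale $\gamma^\epsilon$ so that
$$\|\gamma^\epsilon-x^\epsilon\otimes\varphi^\epsilon\|\leq\eta,\qquad\|\wedge^2\gamma^\epsilon\|\leq\eta.$$
Here $\eta\to0$ as $n\to\infty$, and we assume $\eta\leq c^2/8$. We identify words with their rescaled values at $\gamma$.

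We claim that every final segment $q=\gamma^\epsilon\cdots s_r$ of a $\Sigma$-word has the form
$$q=x^\epsilon\otimes\psi+R,\qquad\|R\|\leq\tfrac c2\|\psi\|.$$
For $q=\gamma^\epsilon s_r$ this holds with $\psi=\varphi^\epsilon s_r$, and $\|\psi\|\geq c$. If it holds for $q$, and the word continues to the left with $\gamma^{\epsilon'}s$, then
$$\gamma^{\epsilon'}sq=x^{\epsilon'}\otimes\psi'+R',\qquad\psi'=\varphi^{\epsilon'}(sx^\epsilon)\psi+\varphi^{\epsilon'}sR.$$
Here $\|\psi'\|\geq\frac c2\|\psi\|$ by (4), and $\|R'\|\leq2\eta\|\psi\|\leq\frac c2\|\psi'\|$. This proves the claim. Also $\|s_0q\|\geq\frac c2\|\psi\|$ for any $s_0\in\Sigma$.

It follows that $p=s_0\gamma^{\epsilon_1}\cdots\gamma^{\epsilon_j}s_j$ has norm at least $(c/2)^{j+1}$, where we allow $j=0$. If $p$ is an initial segment of a longer word $w=pq$, it also follows that $\|w\|\geq\frac12(c/2)^{j+1}\|q\|$. Put
$$\omega(p)=(2/c)^{2j+2}\,\eta^j\,\sigma(s_0)\cdots\sigma(s_j).$$
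Using (3), we obtain
$$\sigma(p)\leq\omega(p),\qquad\mathrm{dist}(\xi(w),\xi(p))\leq2\omega(p).\eqno(5)$$
By (t1), for $n$ large the sum of $\omega(w)^\delta$ over all $\Sigma$-words $w$ is less than $1$. As $\sigma(1)=1$, this shows that $\gamma$ is free from $\Sigma$. It also shows that $\Sigma[\gamma]$ satisfies (t1).

To verify (t2), take a sequence of distinct $\Sigma$-words $w_i$. After passing to a subsequence, we are in one of two cases.

In the first case, for each $j$ the initial segment $s_0\cdots s_j$ of $w_i$ is eventually constant. By (5), $\xi(w_i)$ converges to a point which lies in infinitely many of the closed balls with center $\xi(p)$ and radius $2\omega(p)$. Such points form a $\delta$-null set, since $\sum\omega(p)^\delta<\infty$.

In the second case, $w_i$ begins with $us^{(i)}$, where $u$ is fixed (possibly empty) and the $s^{(i)}\in\Sigma$ are distinct and converge to $x\otimes\varphi$ with $x\in\Lambda$. Then $\omega(us^{(i)})\to0$, and (5) shows that $\xi(w_i)\to ux$. This point lies in $\Gamma\Lambda$, which is a countable union of $\delta$-null sets.

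The same argument applies to $\xi^*(w_i)$, with the words read from the right. Since $\sigma(w_i)\to0$, condition (t2) follows.\hfill$\square$

\ni{\bf Proposition 4.} {\em Let $\Gamma$ be uncountable and $\Gamma_0$ a subgroup of smaller cardinality. There is a $\gamma\in\Gamma$ which is free from $\Gamma_0$.}

\ni{\it Proof.} It is enough to find $\gamma$ with $w(\gamma)\neq1$ for all $\Gamma_0$-words $w$, for then $\Gamma_0$ and $\gamma$ generate their free product. The equation $w=1$ defines a proper closed subset of $\bG$. To see this, apply Proposition 3 in a countable dense subgroup of $\Gamma$ which contains the constants of $w$ and an element of infinite order.

Put $\mu=\max(|\Gamma_0|,\aleph_0)$. Call an irreducible closed set $Z$ {\it large} if $\Gamma\cap Z$ is not covered by $\mu$ proper closed subsets of $Z$. We must show that $\bG$ is large. A closed set which is minimal subject to $|\Gamma\cap Z|>\mu$ is large and of positive dimension. Left and right translates of large sets by $\Gamma$ are large.

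If $Z_1$ and $Z_2$ are large, so is the closure of $Z_1Z_2$. Indeed, given $\mu$ proper closed subsets $Y_i$ of it, we can choose $z_1\in\Gamma\cap Z_1$ with $z_1Z_2\not\subseteq Y_i$ for all $i$, and then $z_2\in\Gamma\cap Z_2$ with $z_1z_2\notin Y_i$ for all $i$.

Now let $Z\ni1$ be large and of maximal dimension. For $a\in\Gamma$, the closure of $Z\cdot aZa^{-1}$ equals $Z$. So $Z$ is a normal subgroup of positive dimension, and $Z=\bG$.\hfill$\square$

\vskip4mm
\centerline{\bf 4. Bars and trails}
\vskip2mm

\ni{\bf 4.1.} In this section $\Gamma$ is any group. A {\it system of length $\alpha$}, where $\alpha$ is an ordinal, consists of a nonempty finite set $F_\beta\subset\Gamma$ and an element $\gamma_\beta\in\Gamma$ for each $\beta<\alpha$. A {\it bar of stage $\beta$} is a pair $(g,\beta)$ with $g\in\Gamma$. Its two {\it ends} are the sets $gF_\beta$ and $\{g\gamma_\beta\}$. A bar {\it lies in} a set $X$ if $X$ contains both its ends.

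A {\it trail} from $a$ to $b$ is a nonempty finite sequence of {\it distinct} bars, each with one end marked as its entrance and the other as its exit. We require that the first entrance contains $a$, that each exit meets the next entrance, and that the last exit contains $b$. A set $X$ is {\it convex} if every bar of every trail between points of $X$ lies in $X$. These notions are invariant under left translation.

We call the system {\it arboreal} if:
\begin{enumerate}
\item[(A1)] there is no trail from a point to itself;
\item[(A2)] any two points are joined by only finitely many trails;
\item[(A3)] each $F_\beta$ is convex, and the bars lying in it have stage less than $\beta$.
\end{enumerate}
Assume this until the end of the section. By (A1), single points are convex and the two ends of a bar are disjoint. Also by (A1), distinct bars cannot have the same ends, so only finitely many bars lie in a finite set. All ends are convex, and we have:

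$(**)$ {\it If a trail not containing the bar $e$ begins and finishes in ends of $e$, then all its bars lie in one end of $e$.}

Indeed, the two ends in question are the same, for otherwise adding $e$ would contradict (A1).

\ni{\bf Lemma 2.} {\em Every finite set $X_0$ is contained in a finite convex set.}

\ni{\it Proof.} Let $X$ be the union of $X_0$ and the ends of all bars on trails between points of $X_0$. It is finite by (A2). If it is not convex, some trail $\pi$ from a point $a\in X$ to a point $b\in X$ has none of its bars lying in $X$.

There is a trail $\pi_a$ from $X_0$ to $a$ whose bars lie in $X$, where we allow $\pi_a$ to be empty if $a\in X_0$. To find it, take a trail between points of $X_0$ with $a$ in an end of one of its bars, and follow it in the direction in which that end is an exit. Choose $\pi_b$ likewise.

If $\pi_a$ and $\pi_b$ have no common bar, then $\pi_a\pi\pi_b^{-1}$ is a trail between points of $X_0$, so $\pi$ lies in $X$. Otherwise, let $e$ be the last bar of $\pi_a$ which occurs in $\pi_b$. The part of $\pi_a\pi\pi_b^{-1}$ strictly between the two occurrences of $e$ is a trail containing $\pi$. By $(**)$ it lies in an end of $e$, hence in $X$. In both cases we have a contradiction.\hfill$\square$

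\ni{\bf Lemma 3.} {\em Let $Y$ be finite and $X\subseteq Y$ convex. Suppose that some bar lies in $Y$ but not in $X$. Then there is a bar $e$ in $Y$ with an end $Z$ disjoint from $X$, such that every other bar in $Y$ lies in $Z$ or in $Y-Z$.}

\ni{\it Proof.} Call a bar in $Y$ maximal if it does not lie in an end of another bar in $Y$. Every bar in $Y$ is maximal or lies in an end of a maximal bar. So the set $\mathcal M$ of maximal bars not lying in $X$ is nonempty.

Take a longest trail made of bars in $\mathcal M$, and let $e$ be its last bar. Suppose that the exit of $e$ meets an end of another $e'\in\mathcal M$. Then $e'$ is on the trail, since the trail cannot be prolonged. Applying $(**)$ to the part after $e'$, we find that $e$ lies in an end of $e'$, which is impossible.

So the last exit of the trail meets no end of another member of $\mathcal M$, and the same holds for the first entrance. As $X$ is convex, one of these two ends is disjoint from $X$. It then meets no end of any other maximal bar, and we take it for $Z$.\hfill$\square$

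\ni{\bf Lemma 4.} {\em Let an arboreal system of length $\alpha$ be given. Let $D$ consist of $1$ and of the elements $a^{-1}b$ such that there is a trail from $a$ to $b$. Let $F$ be a nonempty finite convex set, and $E=E^{-1}$ a set containing $1$, $F$ and all the $F_\beta$. Let $\gamma$ be free from a set $\Sigma\supseteq E^3DE^3$.

Then the system obtained by adding $F_\alpha=F$ and $\gamma_\alpha=\gamma$ is arboreal. If a trail from $a$ to $b$ contains a bar of stage $\alpha$, then $a^{-1}b\in\Sigma[\gamma]$ and $a^{-1}b\notin E^2$.}

\ni{\it Proof.} Let $(g_1,\alpha),\dots,(g_r,\alpha)$ be the bars of stage $\alpha$ on such a trail, in order. If the entrance of the $i$-th is $g_iF$, put $(p_i,q_i,\epsilon_i)=(g_i,g_i\gamma,1)$. Otherwise put $(p_i,q_i,\epsilon_i)=(g_i\gamma,g_i,-1)$. Put $q_0=a$, $p_{r+1}=b$ and $s_i=q_i^{-1}p_{i+1}$. Then
$$a^{-1}b=s_0\gamma^{\epsilon_1}s_1\cdots\gamma^{\epsilon_r}s_r.$$
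The remaining pieces of the trail are empty or are trails of the old system, so each $s_i$ is in $EDE$. If $\epsilon_{i+1}=-\epsilon_i$ and $s_i=1$, then $g_i=g_{i+1}$, which is excluded. So the right side is the value of a $\Sigma$-word. If $a^{-1}b\in E^2$, replacing $s_r$ by $s_rb^{-1}a$ gives a $\Sigma$-word with value $1$, a contradiction.

This proves the last assertion. It implies (A1) and (A3), since $E^2$ contains $1$ and $F_\beta^{-1}F_\beta$ for all $\beta\leq\alpha$. For (A2), note that given $a$ and $b$ there are only finitely many possible words. Each determines the $g_i$, and the old trails between them can be chosen in only finitely many ways.\hfill$\square$

\vskip4mm
\centerline{\bf 5. Generic solutions}
\vskip2mm

\ni{\bf 5.1. Geometries.} We will work with certain classes of objects, called {\it geometries}, which are closed under direct limits of embeddings. Each geometry has a set of {\it frames}. A nonempty family $x=(x_i)_{i\in I}$ of frames generates a subgeometry $\la x\ra$, which has countably many frames if $I$ is finite. We write $x\equiv y$ if there is an isomorphism $\la x\ra\to\la y\ra$ taking each $x_i$ to $y_i$. This isomorphism is unique, and any two families with one member are equivalent.

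For each finite $I$ there is a partial order $x\succeq y$ (``$x$ specializes to $y$'') on the equivalence classes of families indexed by $I$. It has the three properties below, in which $x$ is indexed by $I$, all index sets are finite, and $y$ has the same index set as $z$.
\begin{enumerate}
\item[(G1)] Let $j\notin I$. There is a family $z$ on $I\cup\{j\}$ with $z|I\equiv x$, such that $z\succeq y$ whenever $x\succeq y|I$.
\item[(G2)] Let $b$ be a family on $J$, where $I\cap J=\{i\}$. There is a family $z$ on $I\cup J$ with $z|I\equiv x$ and $z|J\equiv b$, such that $z\succeq y$ whenever $x\succeq y|I$ and $y|J\equiv b$.
\item[(G3)] Let $b$ be a family on $J=J_0\cup\{j\}$, where $J_0\subseteq I$ and $j\notin I$. Assume that $b_j$ is a frame of $\la b|J_0\ra$ and that $x|J_0\equiv b|J_0$. Let $z$ be the extension of $x$ to $I\cup\{j\}$ with $z|J\equiv b$. Then $z\succeq y$ whenever $x\succeq y|I$ and $y|J\equiv b$.
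\end{enumerate}
We now give the classes to be used and verify these properties.

\ni{\bf 5.2. Torsors.} Fix $\bH$ and $k_0$ as in Theorem B. A geometry is a pair $(K,P)$, where $K$ is an extension field of $k_0$ and $P$ is a set with a simply transitive right action of $\bH(K)$. An embedding is a $k_0$-homomorphism of fields together with a compatible map of sets. The frames are the points of $P$. For $p,p'\in P$, we write $p^{-1}p'$ for the element of $\bH(K)$ taking $p$ to $p'$. The field of $\la x\ra$ is generated by the coordinates of the $x_i^{-1}x_j$.

For finite $I$, choose a base index $i$. The tuple $(x_i^{-1}x_j)_{j\neq i}$ determines a point $[x]$ of the $k_0$-scheme $\bH^{I-\{i\}}$, and every point arises in this way. A change of base index is an isomorphism of schemes. We have $x\equiv y$ if and only if $[x]=[y]$. Let $Z_x$ be the closure of $[x]$, and define $x\succeq y$ to mean $[y]\in Z_x$.

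Products of irreducible varieties over $k_0$ are irreducible. For (G1), take for $[z]$ the generic point of $Z_x\times\bH$. For (G2), use the base index $i$ and take the generic point of $Z_x\times Z_b$. For (G3), use a base index $i\in J_0$. The element $b_i^{-1}b_j$ is given by a morphism to $\bH$ from an open subset of $Z_{b|J_0}$. The inverse image of this open set in $Z_x$ contains both $[x]$ and $[y|I]$, because both map to $[b|J_0]$. The graph morphism is continuous and takes these points to $[z]$ and $[y]$. So $z\succeq y$.

The {\it building} of $(K,P)$ is $(P\times\Delta)/\bH(K)$, where $\Delta$ is the building of $\bH$ over $K$. Its panels are infinite, and automorphisms of $(K,P)$ act on it preserving types. Fix a maximal torus and a Borel subgroup containing it, both over $k_0$. Each frame then determines an apartment and a {\it base chamber} in it, and all such pairs arise from frames. In (G1), $z_i^{-1}z_j$ is a generic point of $\bH$, so the base chamber of $z_j$ differs from those of the other frames $z_i$.

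\ni{\bf 5.3. Polygons.} Fix $m\geq3$. A geometry is a bipartite graph of diameter $m$ and girth $2m$, with vertex types $0$ and $1$. It need not be thick. All graph homomorphisms preserve types. A frame is a labelled cycle $(v_0,\dots,v_{2m-1})$ with $v_0$ of type $0$. This is the same as an apartment with a base chamber $v_0v_1$.

Geodesics of length less than $m$ are unique, and embeddings are isometric. The subgeometry $\la x\ra$ is the closure of the cycles $x_i$ under geodesics of length less than $m$. Define $x\succeq y$ to mean that some homomorphism $\la x\ra\to\la y\ra$ takes each $x_i$ to $y_i$.

If a homomorphism and an embedding agree at the endpoints of a geodesic of length less than $m$, they agree along it. Hence, if they agree on a family of frames, they agree on the subgeometry it generates. This proves the uniqueness of isomorphisms, the antisymmetry of $\succeq$, and (G3).

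For (G1) and (G2) we use Tits' free completion [18]. Let $Y$ be a bipartite graph of girth $2m$ without isolated vertices. Join by a new path of length $m-1$ every pair of vertices whose types allow this and whose distance is greater than $m-1$, and so at least $m+1$ (possibly infinite). Cycles using one, two, or more new paths have length at least $(m-1)+(m+1)$, $2(m-1)+2$ and $3(m-1)$ respectively. So the girth is unchanged.

Repeating this infinitely often gives a geometry $\widehat Y$, which is the closure of $Y$ under geodesics. Every homomorphism from $Y$ to a geometry extends to $\widehat Y$, because in a geometry any two vertices of suitable types are joined by a walk of length $m-1$.

For (G1), take for $Y$ the disjoint union of $\la x\ra$ and a $2m$-cycle. Note that the new frame is disjoint from $\la x\ra$, and that every vertex of $\la x\ra$ acquires a new neighbor in $\widehat Y$. For (G2), glue $\la x\ra$ and $\la b\ra$ along the cycles $x_i$ and $b_i$. In either piece, a path which leaves the common cycle and then returns to it has length at least $m$. So the glued graph has girth $2m$, and we take its completion. In both cases the extension of homomorphisms gives the required specializations.

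\ni{\bf 5.4.} A finite product of the above classes, with frames and all other notions taken componentwise, again has the properties in 5.1. Its buildings are the products of the buildings of the factors. Every admissible Coxeter system is a product of Weyl groups of root systems and dihedral groups, so it is the type of one of these classes.

\ni{\bf 5.5.} Fix such a class and an arboreal system in $\Gamma$. Suppose that for each stage $\beta$ we have a family $b_\beta$ of frames indexed by $F_\beta\cup\{\gamma_\beta\}$. A {\it solution} on a nonempty finite set $Y\subset\Gamma$ is a family $(x_a)_{a\in Y}$ such that
$$(x_{gf})_{f\in F_\beta\cup\{\gamma_\beta\}}\equiv b_\beta\quad\text{for every bar $(g,\beta)$ lying in $Y$.}$$
It is {\it generic} if it specializes to every solution on $Y$. A generic solution is unique up to equivalence, and its translates are generic solutions on the translates of $Y$.

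We say that the $b_\beta$ form a {\it labelling} if each $b_\beta|F_\beta$ is a generic solution on $F_\beta$, and the frame of $b_\beta$ indexed by $\gamma_\beta$ belongs to $\la b_\beta|F_\beta\ra$. By (A3), the condition on $b_\beta$ involves only earlier stages.

\ni{\bf Proposition 5.} {\em In a labelled arboreal system, every nonempty finite set $Y$ has a generic solution. Its restriction to any nonempty convex subset of $Y$ is generic.}

\ni{\it Proof.} We use induction on $|Y|$, the case $|Y|=1$ being clear. Let $X$ be a nonempty proper convex subset of $Y$, for instance a point. We will find a set $Y'$ with $X\subseteq Y'\subsetneq Y$ such that the generic solution $x$ on $Y'$ extends to a generic solution on $Y$. By induction and uniqueness, this proves both assertions.

If every bar in $Y$ lies in $X$, remove one point of $Y-X$ to get $Y'$, and apply (G1).

Otherwise take $e=(g,\beta)$ and $Z$ as in Lemma 3, and put $Y'=Y-Z$. Let $J$ be the union of the ends of $e$, and $b$ the translate of $b_\beta$ indexed by $J$. Every bar in $Y$ other than $e$ lies in $Y'$ or in $Z$, and $b|Z$ is a solution on $Z$. So a family $y$ on $Y$ is a solution if and only if $y|Y'$ is a solution and $y|J\equiv b$.

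If $Z=gF_\beta$, then $Y'\cap J=\{g\gamma_\beta\}$, and (G2) gives a generic solution extending $x$. If $Z=\{g\gamma_\beta\}$, then $J_0=gF_\beta$ is a convex subset of $Y'$. By induction $x|J_0$ is generic, so $x|J_0\equiv b|J_0$, and (G3) applies.\hfill$\square$

\vskip4mm
\centerline{\bf 6. Proof of Theorem B}
\vskip2mm

\ni{\bf 6.1.} By Proposition 1, the results of \S3 apply to $\Gamma$. Fix a class of geometries of type $(W,S)$ as in 5.4. For the second assertion of the theorem, take the class in 5.2.

Let $\kappa=|\Gamma|$. Choose a list $(X_\alpha,\beta_\alpha,n_\alpha,g_\alpha)_{\alpha<\kappa}$ in which every quadruple of the following kind occurs $\kappa$ times: a nonempty finite subset of $\Gamma$, an ordinal less than $\kappa$, a natural number, and a nontrivial element of $\Gamma$. We will construct a labelled arboreal system of length $\kappa$ by recursion. As soon as $F_\beta$ is chosen, we enumerate by natural numbers the frames of the geometry generated by the generic solution on $F_\beta$.

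Suppose that the stages less than $\alpha$ have been constructed, and let $D=D^{-1}$ be as in Lemma 4. If $\Gamma$ is countable, we assume inductively that $D$ is contained in a thin set $\Sigma$; initially $D=\{1\}$. If $\Gamma$ is uncountable, $D$ lies in the subgroup generated by the $F_\beta$ and $\gamma_\beta$ with $\beta<\alpha$, which has cardinality less than $\kappa$. In both cases, for every finite set $E\ni1$, Proposition 3 or 4 gives an element free from $EDE$.

{\it Choice of $F_\alpha$.} By Lemma 2, choose a finite convex set $X$ containing $X_\alpha$, and containing $F_{\beta_\alpha}$ if $\beta_\alpha<\alpha$. Put $g=g_\alpha$ and $E=\{1,g\}\cup X\cup X^{-1}$, and let $c$ be free from $E^2DE^2$. Then $D$ contains none of the elements $a^{-1}c$, $a^{-1}gc$ $(a\in X)$ and $c^{-1}gc$. So $c$ and $gc$ are distinct points outside $X$, and no trail joins them to $X$ or to each other. Put
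$$F_\alpha=X\cup\{c,gc\}.\eqno(6)$$
This set is convex, and every bar lying in it lies in $X$.

{\it Choice of $\gamma_\alpha$.} If $\Gamma$ is countable, let $E_\alpha$ be the finite set $\{1\}\cup\bigcup_{\beta\leq\alpha}(F_\beta\cup F_\beta^{-1})$. By Proposition 3, choose $\gamma_\alpha$ free from $\Sigma'=E_\alpha^3\Sigma E_\alpha^3$ with $\Sigma'[\gamma_\alpha]$ thin. If $\Gamma$ is uncountable, let $E_\alpha$ be the subgroup generated by the $F_\beta$ with $\beta\leq\alpha$ and the $\gamma_\beta$ with $\beta<\alpha$. By Proposition 4, choose $\gamma_\alpha$ free from $E_\alpha$. By Lemma 4 the enlarged system is arboreal, and in the countable case the new $D$ lies in the thin set $\Sigma'[\gamma_\alpha]$.

{\it Choice of $b_\alpha$.} Let $b_\alpha|F_\alpha$ be the generic solution on $F_\alpha$, which exists by Proposition 5. If $\beta_\alpha<\alpha$, its restriction to the convex set $F_{\beta_\alpha}$ is generic. We then assign to $\gamma_\alpha$ the $n_\alpha$-th frame of the subgeometry generated by this restriction. Otherwise we assign to $\gamma_\alpha$ any frame of $\la b_\alpha|F_\alpha\ra$.

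At a limit ordinal $\alpha\leq\kappa$, conditions (A1) and (A3) clearly persist, and we check (A2). If $\alpha=\kappa$, any two points lie in some $F_\beta$, which is finite and convex. If $\alpha<\kappa$, then $\Gamma$ is uncountable. When $a$ and $b$ are joined by a trail, $a^{-1}b\in E_\beta$ for some $\beta<\alpha$. By Lemma 4, all trails from $a$ to $b$ then belong to the system of length $\beta$, so they are finite in number. This completes the recursion.

\ni{\bf 6.2.} In the resulting system, the nonempty finite convex sets form a directed set which is stable under left translation. By Proposition 5, the geometries generated by their generic solutions form a direct system of embeddings. Let $\Omega$ be its limit. It is generated by a family $(x_a)_{a\in\Gamma}$ whose restriction to each nonempty finite convex set is the generic solution. By uniqueness of generic solutions, each $g\in\Gamma$ induces a unique automorphism of $\Omega$ with $g\,x_a=x_{ga}$. This defines an action of $\Gamma$.

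Let $q$ be a frame of $\Omega$. For some $\beta$ and $n$, it is the $n$-th frame of $\la x|F_\beta\ra$. Choose $\alpha>\beta$ with $\beta_\alpha=\beta$ and $n_\alpha=n$. The equation given by the bar $(1,\alpha)$ says that
$$q=x_{\gamma_\alpha}=\gamma_\alpha x_1.$$
So $\Gamma$ is transitive on the frames of $\Omega$, and hence strongly transitive on its building.

Finally, the generic solution on the set (6) is obtained from that on $X$ by two applications of (G1). By 5.2 and 5.3, the frames $x_c$ and $x_{gc}=g\,x_c$ have different base chambers. Every $g\neq1$ occurs in our list, so the action on the building is faithful. In a polygon factor, every vertex of $\la x|X\ra$ has a neighbor outside $\la x|X\ra$. As $X$ can be made to contain any given finite set, all valencies are infinite. Thus all panels are infinite.

For the class in 5.2 we have $\Omega=(K,P)$. The choice of a point of $P$ identifies $P$ with $\bH(K)$, and the automorphism group of $\Omega$ with $\bH(K)\rtimes\mathrm{Aut}(K/k_0)$. This gives the second assertion, and Theorem B is proved.\hfill$\square$

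\vskip4mm
\centerline{\bf 7. Proof of Theorem A}
\vskip2mm

We may assume $S\neq\emptyset$. The adjoint group of $\bG$ has a direct factor $R_{k'/k}(\bG')$, where $k'/k$ is finite and separable and $\bG'$ is adjoint, absolutely simple and $k'$-anisotropic. Let $\Gamma$ be the image of $\bG(k)$ in $\bG'(k')$.

The field $k$ is not algebraic over a finite field, for otherwise $\bG$ would be quasi-split by Lang's theorem. So $\bG$ is defined over an infinite finitely generated subfield $k_1$. The group $\bG(k_1)$ is Zariski-dense in $\bG$ ([4], 18.3). Its image $\Gamma_1\subseteq\Gamma$ is therefore Zariski-dense in $\bG'$, and consists of matrices over a finitely generated field. Such matrices of finite order have bounded order, and $\bG'$ does not have finite exponent. So $\Gamma_1$ contains an element of infinite order.

As $\bG'$ is anisotropic, $\Gamma$ satisfies (a) or (c) of Theorem B. Hence $\bG(k)$ acts strongly transitively, through $\Gamma$, on a building of type $(W,S)$ with infinite panels. Theorem A follows from 2.1.\hfill$\square$

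\ni{\it Proof of the Corollary.} In both cases $G$ is compact. So all its Tits systems are spherical by Theorem 1 of [5], and their Weyl groups are admissible by [18]. Conversely, every admissible system occurs by Theorem A. For a Lie group, we use the fact that $G$ maps onto the group of real points of an anisotropic adjoint simple group.\hfill$\square$

\vskip4mm
\centerline{\bf References}
\vskip2mm

\ni 1. H.\,Abels, G.\,A.\,Margulis, G.\,A.\,Soifer, {\it Semigroups containing proximal linear maps}, Israel J.\,Math.\,{\bf 91} (1995), 1--30.

\ni 2. P.\,Abramenko, K.\,S.\,Brown, {\it Buildings: Theory and Applications}, Graduate Texts in Mathematics 248, Springer (2008).

\ni 3. P.\,Abramenko, M.\,C.\,B.\,Zaremsky, {\it Some reductive anisotropic groups that admit no non-trivial split spherical $BN$-pairs}, arXiv:1108.4913.

\ni 4. A.\,Borel, {\it Linear Algebraic Groups}, 2nd edition, Springer (1991).

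\ni 5. P.-E.\,Caprace, T.\,Marquis, {\it Can an anisotropic reductive group admit a Tits system?}, Pure Appl.\,Math.\,Q.\,{\bf 7} (2011), 539--557.

\ni 6. E.\,W.\,Ellers, N.\,Gordeev, {\it Intersection of conjugacy classes with Bruhat cells in Chevalley groups}, Pacific J.\,Math.\,{\bf 214} (2004), 245--261.

\ni 7. T.\,Gelander, Y.\,Glasner, G.\,Soifer, {\it Maximal subgroups of countable groups, a survey}, arXiv:1909.09361.

\ni 8. Y.\,Guivarc'h, {\it Produits de matrices al\'eatoires et applications aux propri\'et\'es g\'eom\'etriques des sous-groupes du groupe lin\'eaire}, Ergodic Theory Dynam.\,Systems {\bf 10} (1990), 483--512.

\ni 9. M.\,Hull, D.\,Osin, {\it Transitivity degrees of countable groups and acylindrical hyperbolicity}, Israel J.\,Math.\,{\bf 216} (2016), 307--353.

\ni 10. G.\,A.\,Margulis, G.\,A.\,Soifer, {\it Maximal subgroups of infinite index in finitely generated linear groups}, J.\,Algebra {\bf 69} (1981), 1--23.

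\ni 11. G.\,Prasad, {\it Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull.\,Soc.\,Math.\,France {\bf 110} (1982), 197--202. (For the compactness of anisotropic groups over local fields.)

\ni 12. G.\,Prasad, {\it Weakly-split spherical Tits systems in quasi-reductive groups}, Amer.\,J.\,Math.\,{\bf 136} (2014), 807--832.

\ni 13. N.\,Spaltenstein, {\it Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Mathematics 946, Springer (1982).

\ni 14. K.\,Tent, {\it Very homogeneous generalized $n$-gons of finite Morley rank}, J.\,London Math.\,Soc.\,{\bf 62} (2000), 1--15.

\ni 15. J.\,Tits, {\it Classification of algebraic semisimple groups}, Proc.\,Sympos.\,Pure Math.\,{\bf 9}, AMS (1966), 33--62.

\ni 16. J.\,Tits, {\it Free subgroups in linear groups}, J.\,Algebra {\bf 20} (1972), 250--270.

\ni 17. J.\,Tits, {\it Buildings of spherical type and finite $BN$-pairs}, Lecture Notes in Mathematics 386, Springer (1974).

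\ni 18. J.\,Tits, {\it Endliche Spiegelungsgruppen, die als Weylgruppen auftreten}, Invent.\,Math.\,{\bf 43} (1977), 283--295.

\ni 19. G.\,M.\,Tomanov, {\it Generalized group identities in linear groups}, Mat.\,Sb.\,{\bf 123} (1984), 35--49.

\end{document}
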